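# The optimal Hausdorff gauge for Lipschitz maps onto a segment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an analytic subset of a complete doubling metric space, in particular a Borel subset of $\mathbb R^n$, can be mapped onto a segment by a Lipschitz function whenever it has positive Hausdorff measure for the gauge $r/\log\log(1/r)$. We also show that this gauge is optimal, even for compact planar sets. For these spaces and one-dimensional targets, this replaces the dimension hypothesis in a theorem of Keleti, Máthé and Zindulka by the exact threshold.

## 1. Introduction

How large does a set have to be to guarantee a Lipschitz map onto a segment? Positive length is necessary. A conjecture of Kolmogorov [8] would have made it sufficient in $\mathbb R^n$, but Vitushkin, Ivanov and Melnikov [11] (see also [4]) found a planar counterexample. Using the ultrametric subsets of Mendel and Naor [10], Keleti, Máthé and Zindulka [5] proved that every analytic metric space of Hausdorff dimension greater than $k$ has a Lipschitz map onto $[0,1]^k$.

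This leaves the sets of dimension exactly $k$. Gáspár [2] recently settled the case of subsets of $\mathbb R^k$, where positive measure suffices. Zindulka [12] showed, under a weak doubling condition, that positive $\mathcal H^k$ measure gives a surjection that is Hölder of every exponent below $1$. For Lipschitz maps from Borel sets $A\subset\mathbb R^n$ onto a segment, the best published gauge condition we know comes from the projection theorem [9, Chapter 9]: $\mathcal H^\varphi(A)>0$ suffices if $\int_0\varphi(r)r^{-2}\,dr<\infty$. This covers $\varphi(r)=r/(\log\frac1r)^q$ for $q>1$.

We show that the true threshold is
$$\varphi_0(r)=\frac{r}{\log\log(100/r)}\qquad(0<r\le1).$$
Recall that a metric space is *doubling* if every ball can be covered by a bounded number of balls of half the radius.

**Theorem 1.1.** *Let $A$ be an analytic subset of a complete doubling metric space. If $\mathcal H^{\varphi_0}(A)>0$, then $A$ can be mapped onto $[0,1]$ by a Lipschitz function.*

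Together with a matching construction this gives a characterization.

**Theorem 1.2.** *Let $\varphi$ be a gauge function such that, near $0$, $\varphi(r)/r$ is nondecreasing and $\varphi(r)/r^2$ is nonincreasing. The following are equivalent.*

1. *Every analytic subset of a complete doubling metric space with positive $\mathcal H^\varphi$ measure has a Lipschitz map onto $[0,1]$.*
2. *Every compact subset of $\mathbb R^2$ with positive $\mathcal H^\varphi$ measure has a Lipschitz map onto $[0,1]$.*
3. *$\varphi(r)=O\big(r/\log\log\frac1r\big)$ as $r\to0$.*

Here is the idea behind Theorem 1.1. Given a Frostman measure $\mu$, we look for growing sets that have measure $\tau$ at time $\tau$ and spread with speed at least $1$. The time at which a point is reached is then a Lipschitz function with a large image. Most of the measure is consumed by one rapidly growing ball. When its sphere meets a concentration of measure, we cut the heavy annulus into smaller balls. Every cut leaves behind a boundary that must keep moving, and such boundaries accumulate from all scales. We prove that at each scale their total consumption has an exponential tail, so that $N$ scales cost only a factor $\log N$.

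We borrow several familiar devices: Calderón–Zygmund and Whitney decompositions, balls with random radii as in [1], correlated random choices in the spirit of [7], and Khas'minskii's lemma [6]. The example in Section 5 is a quantitative construction in the spirit of [11].

## 2. Guides and fires

In Sections 2 and 3, $X$ is a compact doubling space of diameter at most $1$, isometrically embedded in a Banach space $Y$. Balls are closed balls of $Y$, and $S^{+a}=\bigcup_{y\in S}B(y,a)$. Lebesgue measure is denoted by $|\cdot|$. We fix a nonzero Borel measure $\mu$ on $X$ and assume that
$$\mu(B(z,r))\le\varepsilon r,\qquad |\{d(z,x):x\in X\}|=0\qquad(z\in X,\ r>0).\tag{2.1}$$
Constants $C,c>0$ depend only on the doubling constant, and $\varepsilon$ is sufficiently small in terms of it.

### Thin spheres and Whitney balls

Let $\nu_z$ be the image of $\mu$ under $d(z,\cdot)$. Let $U_z$ be the union of the bounded open intervals $J\subset(0,\infty)$ with $\nu_z(J)>400\varepsilon|J|$, and put $F_z=[0,\infty)\setminus U_z$. Then
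$$|U_z\cap[0,p]|\le p/100,\qquad \nu_z(J)\le400\varepsilon|J|\ \text{ for closed intervals $J$ meeting }F_z.\tag{2.2}$$
For the first inequality, note that the defining intervals that meet $[0,p]$ lie in $[0,2p]$, and use subcovers of multiplicity two. The second follows from the definition and (2.1). It also gives $\nu_z(F_z)=0$, because $\nu_z$ is carried by a null set.

The function $\rho_z(x)=\operatorname{dist}(d(z,x),F_z)$ is $1$-Lipschitz, and $\rho_z(x)\le d(z,x)/100$.

Choose $Z_0\subset Z_1\subset\cdots\subset X$, where $Z_i$ is maximal with mutual distances greater than $2^{-i}$, and let $Z=\bigcup Z_i$. The set
$$X_0=\{x\in X:\rho_z(x)>0\text{ for all }z\in Z\}$$
has full measure. A *net ball of level $i$* is a ball $b=B(z_b,r_b)$ with $z_b\in Z_i$ and $r_b=2^{-i}$.

For a $1$-Lipschitz function $w:X\to[0,200]$, let $\mathcal W(w)$ consist of the net balls with $100r_b\le w(z_b)\le400r_b$. They cover $\{w>0\}$, and
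$$96r_b\le w(x)\le404r_b\qquad(b\in\mathcal W(w),\ x\in X\cap4b).\tag{2.3}$$
Thus the balls $b\in\mathcal W(w)$ with $x\in4b$ have levels differing by at most $2$. Their number is at most a constant $D$.

A *chain* for $(z,x,t)$ is a sequence $b_1,\dots,b_n$, $n\ge1$, such that $b_1\in\mathcal W(\rho_z)$, $b_{j+1}\in\mathcal W(\rho_{z_{b_j}})$, $x\in3b_j$ for all $j$, and $r_{b_n}\le t$. Put
$$y_t(z,x)=\theta^{n},$$
where $n$ is the least length of a chain; put $y_t(z,x)=0$ if there is none. The constant $\theta\le1/2$ is fixed in the proof of Lemma 2.2.

### Guides

For a net ball $b$ of level $i$ and a point $z$ that first appears in $Z_n$, put
$$\pi_b(z)=\min(1,2^{i-n})^{\kappa}\,(1+2^id(z,z_b))^{-\kappa}.$$
By doubling, a large constant $\kappa$ gives $\sum_z\pi_b(z)\le C$. Also $\pi_b(z_b)=1$. If $b,b'$ have comparable radii and $4b$ meets $4b'$, then $\pi_b$ and $\pi_{b'}$ are comparable.

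Let $\xi(z,l)$, for $z\in Z$ and $l\in\mathbb Z$, be independent exponential variables of mean $1$. The *guide* $\gamma(b)$ is the first coordinate of the pair $(z,l)\in Z\times\{i-2,i-1,i\}$ minimizing $\xi(z,l)/\pi_b(z)$. Thus $\mathbb P(\gamma(b)=z)\le\pi_b(z)$.

Consider net balls whose levels differ by at most $2$ and whose fourfold dilates share a point. If $b$ is any one of them, then
$$\mathbb P(\text{all of them have guide }z)\ge c\,\pi_b(z).\tag{2.4}$$
Indeed, they all use a common index $l$. It suffices that $\xi(z,l)/\min_b\pi_b(z)$ be smaller than $\xi(z',l')/\max_b\pi_b(z')$ for all other pairs involved.

Define the *generations* $\mathcal B_m=\mathcal W(w_m)$ by $w_0=200$ and
$$w_{m+1}(x)=\max_{b\in\mathcal B_m,\ x\in4b}\ \min\big(\rho_{\gamma(b)}(x),\ r_b,\ 4r_b-d(x,z_b)\big),\tag{2.5}$$
where an empty maximum is $0$. These functions are $1$-Lipschitz, they are positive on $X_0$, and $w_{m+1}\le w_m/96$.

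Let $\mathcal G(t)$ be generated by the variables $\xi(z,l)$ with $2^{-l}\ge t$. By induction on $m$, $\mathcal G(t)$ determines $\max(w_m,t)$. Hence it determines the balls of radius at least $t$ in every generation, together with their guides.

**Lemma 2.1** (Khas'minskii). *If $a_j\ge0$ are adapted to $(\mathcal F_j)$ and $\mathbb E[\sum_{i\ge j}a_i\mid\mathcal F_j]\le M$ for all $j$, then $\mathbb E[\exp(\sum_j a_j/(2M))\mid\mathcal F_0]\le2$.*

*Proof.* We have $(\sum a_j)^p\le p!\sum_{i_1\le\dots\le i_p}a_{i_1}\cdots a_{i_p}$. Successive conditioning bounds the conditional $p$th moment by $p!M^p$. ∎

For $x\in X_0$ and $t,r_0>0$ put
$$\Sigma_m(t)=\sum_{b\in\mathcal B_m,\ x\in4b}\Big(y_t(z_b,x)+y_t(\gamma(b),x)\mathbf 1_{\{\rho_{\gamma(b)}(x)\le4r_b\}}\Big),\qquad S(t)=\sum_{m:\ t\le w_m(x)\le r_0}\Sigma_m(t).$$

**Lemma 2.2.** *For a suitable constant $\theta$ we have $\mathbb E[e^{cS(t)}\mid\mathcal G(r_0)]\le2$.*

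*Proof.* Say that $b$ is *near* $x$ if $x\in4b$. Reveal the variables $\xi(\cdot,l)$ in increasing order of $l$, and stop when all those with $2^{-l}\ge w_m(x)/5$ are known. This is a stopping time; call its $\sigma$-algebra $\mathcal F_m$. By (2.3), $\mathcal F_m$ determines the balls of $\mathcal B_m$ near $x$ and the guides of all earlier balls near $x$. The guides of the balls of $\mathcal B_m$ near $x$ use only unrevealed variables.

Call $z$ *$m$-admissible* if $\rho_z(x)\le4r_b$ for some $b\in\mathcal B_m$ near $x$. The centres of these balls are $m$-admissible. If all these balls have the same $m$-admissible guide $z$, then
$$\rho_z(x)/16\le w_{m+1}(x)\le\rho_z(x).$$
In that case let $b_1\in\mathcal W(\rho_z)$ with $x\in3b_1$, and let $b'\in\mathcal B_{m+1}$ be near $x$. Their radii are comparable, so $\pi_{b'}(z_{b_1})\ge c$. Moreover,
$$\rho_{z_{b_1}}(x)\le3r_{b_1}/100\le\rho_z(x)/3200\le4r_{b'},$$
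so $z_{b_1}$ is $(m+1)$-admissible.

Now let $z$ be $m$-admissible, with shortest chain $b_1,\dots,b_n$ for $(z,x,t)$, and let $b\in\mathcal B_m$ be near $x$. By (2.4) and the preceding paragraph there is a constant $c_1\in(0,1)$ with the following property. Given $\mathcal F_m$, with probability at least $c_1^n\pi_b(z)$ the common guides near $x$ in successive generations are $z,z_{b_1},\dots,z_{b_{n-1}}$. On this event $w_{m+n}(x)\le404t$, so $w_{m+n+2}(x)<t$. These events are disjoint for different $z$. Taking $\theta=c_1/2$, we obtain
$$\mathbb E[\Sigma_m(t)\mid\mathcal F_m]\le2D\sum_{n\ge1}2^{-n}\,\mathbb P\big(w_{m+n+2}(x)<t\mid\mathcal F_m\big).$$
At most $n+2$ indices $m$ satisfy $w_m(x)\ge t>w_{m+n+2}(x)$. Hence the conditional expectations of the tails of $S(t)$ are bounded by $C$. Since $\Sigma_m(t)\le2D$ is $\mathcal F_{m+1}$-measurable, Lemma 2.1 applies, starting at the first $m$ with $w_m(x)\le r_0$. ∎

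### Fires

A fire is a growing ball that ignites small balls just ahead of itself. Let $K=200D/\theta$ and
$$h_z(p)=\int_0^p(\mathbf 1_{\mathbb R\setminus U_z}+K^{-1}\mathbf 1_{U_z}).$$

A *wave* has a centre $z\in Z$, a closed time interval called its *period*, and an interval of radii called its *range*. Its initial radius is chosen in the range, independently of all other choices, so that its image under $h_z$ is uniformly distributed. Its radius $P(\tau)$ takes this value at the start of the period, and $h_z(P(\tau))-\tau$ is constant on $\mathbb R$. Thus $P$ grows with speed between $1$ and $K$, and with speed $K$ in $U_z$.

For $b\in\mathcal W(\rho_z)$ put $u_b=r_b/K$, and define $t_b$ by $P(t_b)=d(z,z_b)$. If $[t_b-4u_b,t_b+4u_b]$ meets the period of the wave, then $b$ becomes a *child*: a wave with centre $z_b$, this interval as period, and range $[r_b,2r_b]$.

A *fire* consists of a root wave and all its descendants, which we call *sparks*. Different occurrences of a ball in this tree are different sparks. If the root has period $I$ and range $[p_0,p_0+\ell]$, we always assume $K|I|\le\ell/10$.

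For $b\in\mathcal W(\rho_z)$ and $P\ge0$ we have $100r_b\le\operatorname{dist}(P,F_z)+|P-d(z,z_b)|$. It follows that
$$d(z,z_b)\le P+4r_b\quad\Longrightarrow\quad3b\subset B\big(z,P+\tfrac1{10}\operatorname{dist}(P,F_z)\big).\tag{2.6}$$
By (2.2), the radius of a spark $b$ stays below $2.1r_b$ during its period. So its children $b'$ satisfy $3b'\subset3b$ and $u_{b'}\le u_b/100$. At the end of the period of $b$, the ball of its parent contains $3b$. Finally, the triples of all sparks lie in the nonrandom set
$$Q=\big\{x:\ |d(z,x)-P|\le\tfrac1{10}\operatorname{dist}(P,F_z)\text{ for some }P\in[p_0,p_0+1.1\ell]\big\},$$
where $z$ is the centre of the root.

A spark is *due* at time $t_b-3u_b$. A *setting* $\omega$ declares each spark on or off. It is *legal* at $\tau\in I$ if the sparks with $\tau<t_b-4u_b$ are off and those with $\tau>t_b-2u_b$ are on. A wave is *lit* if it and all its ancestors are on; the root is always on.

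For any setting, let $V(\omega)$ be the union of the initial balls of the lit waves, intersected with $X_0$. For a legal pair $(\tau,\omega)$, let $V(\tau,\omega)\subset Y$ be the union of the balls at time $\tau$ of those lit waves for which $\tau$ lies in their own period and in the periods of all their ancestors.

**Lemma 2.3.** *Let $(\tau,\omega)$ be legal, and let $P$ be the radius of the root at time $\tau$.*

*(a) $B(z,P)\subset V(\tau,\omega)\subset B(z,P+\frac1{10}\operatorname{dist}(P,F_z))$. In particular, for each $p\in F_z$, the set $V(\tau,\omega)$ contains $B(z,p)$ or is contained in it.*

*(b) If $(\tau',\omega')$ is legal, $\tau'\ge\tau$ and $\omega'\ge\omega$, then $V(\tau,\omega)^{+(\tau'-\tau)}\subset V(\tau',\omega')$.*

*(c) $V(\tau,\omega)\cap X_0=V(\omega)$.*

*Proof.* Part (a) follows from (2.6).

For (b), follow a wave contributing to $V(\tau,\omega)$. It grows with speed at least $1$. Suppose that its period, or that of an ancestor, ends before $\tau'$, and let $b$ be the first to end. At that moment our ball lies in $3b$, hence in the ball of the parent of $b$. Continue with this parent. The depth decreases, so the process terminates.

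For (c), suppose that $x\in X_0$ lies in the current ball of a contributing wave but not in its initial ball. The wave reached $x$ at some time $\tau''\le\tau$ in its period. Choose a ball $b\ni x$ from the Whitney family of this wave. Then $|t_b-\tau''|\le u_b$, so $b$ is a child, and it is on by legality. Hence $x\in V(\omega)$.

Conversely, a lit wave either contributes to $V(\tau,\omega)$, or there is a spark $b$ closest to the root on its branch whose period has ended. In the latter case its initial ball lies in $3b$, which is inside the ball of a contributing wave. ∎

Call a spark *active* at $\tau$ if $|\tau-t_b|\le6u_b$. Its ancestor sparks are then active too. For a Borel set $R\subset X$ and $t>0$, define the *load* of the fire by
$$L_{R,t}(\tau)=\sum_{b\text{ active at }\tau,\ r_b\le t}\frac{\mu(R\cap3b)}{u_b}.$$

**Lemma 2.4.** *(a) For $0<\lambda\le c/\varepsilon$ and every $\tau$,*
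$$\mathbb E\,e^{\lambda L_{R,t}(\tau)}\le1+\frac{C\lambda}{\ell}\int_{R\cap Q}y_t(z,x)\,d\mu(x).$$

*(b) For $x\in X$, the expected number of sparks $b$ due in $I$ with $x\in3b$ and $r_b\le t$ is at most $C|I|\ell^{-1}y_t(z,x)\mathbf 1_Q(x)$.*

*Proof.* (a) Put
$$\alpha_b=\mathbf 1_{\{r_b\le t\}}\frac{\mu(R\cap3b)}{u_b},\qquad\beta_b=\frac1{u_b}\int_{R\cap3b}y_t(z_b,\cdot)\,d\mu.$$
By monotone convergence we may truncate the tree at a finite depth. We show by induction from the leaves that, given the ancestors of $b$, the load $L_b$ of its strict descendants satisfies $\mathbb Ee^{\lambda L_b}\le1+\lambda\beta_b$.

Consider a wave with centre $z'$ and condition on its initial radius. Let $\varrho=\operatorname{dist}(P(\tau),F_{z'})$. Its active children have radii comparable to $\varrho$, and their triples lie in $\{|d(z',\cdot)-P(\tau)|\le\varrho\}$. By (2.2) and bounded overlap, $\sum_{\rm active}(\alpha_b+\beta_b)\le C\varepsilon$. By independence and the induction hypothesis, the conditional exponential moment of the load of its descendants is at most
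$$\exp\Big(\lambda\sum_{\rm active}(\alpha_b+\beta_b)\Big)\le1+2\lambda\sum_{\rm active}(\alpha_b+\beta_b).$$

Let $H$ be the length of the image of the range under $h_{z'}$. A given child $b$ is active with probability at most $12u_b/H$. On $3b$, both $\mathbf 1_{\{r_b\le t\}}$ and $y_t(z_b,\cdot)$ are at most $y_t(z',\cdot)/\theta$. Averaging over the initial radius therefore gives the bound
$$1+\frac{48D\lambda}{\theta H}\int y_t(z',\cdot)\,d\mu,$$
where the integral is over the part of $R$ covered by triples of possible children. If the wave is a spark $b'$, then $H\ge r_{b'}/2=Ku_{b'}/2$ by (2.2), and the choice of $K$ closes the induction. For the root, use $H\ge\ell/K$.

(b) Each spark in question is the end of a chain $b_1,\dots,b_n$ for $(z,x,t)$. There are at most $D^n$ chains of length $n$. For $b_{j+1}$ to be a child of $b_j$ we need $|t_{b_{j+1}}-t_{b_j}|\le5u_{b_j}$. This depends only on the initial radius of $b_j$ and has probability at most $20/K$. Given these radii, the initial radius of the root makes $b_n$ due in $I$ with probability at most $K|I|/\ell$. Sum over $n$, using $20D/K\le\theta$. ∎

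## 3. A measure of small linear growth can be spread along a line

The goal of this section is the following statement.

**Proposition 3.1.** *There is a constant $c_0>0$ with the following property. Assume (2.1), and put $N=e^{c_0/\varepsilon}$ and $\delta=e^{-N}$. Then there are finitely many disjoint intervals $I\subset[0,\mu(X)]$ with $0<|I|\le\delta$, and Borel sets $X_I\subset X$, such that*
$$\mu(X_I)\le|I|,\qquad\sum_I\mu(X_I)\ge(1-C\varepsilon)\mu(X),$$
*and $d(x,x')\ge\operatorname{diam}(I\cup J)$ whenever $x\in X_I$, $x'\in X_J$ and $I\ne J$.*

The constant $c_0$ is chosen last, and the other constants do not depend on it.

### Blocks

An *expression* is built from $\emptyset$, $Y$, fixed balls and fires by finitely many unions and intersections. Some sparks are *pending*: they are variables, common to all occurrences of their fire. Every other spark is *frozen*, on or off, separately in each occurrence.

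An expression $E$ defines $E(\omega)\subset X_0$ for every setting of the pending sparks, and $E(\tau,\omega)\subset Y$ for legal pairs. Inclusions between expressions are meant in both senses. We write $\mathbf 0$ and $\mathbf 1$ for the settings "all off" and "all on". Lemma 2.3(c) holds for all expressions, and Lemma 2.3(b) holds for those without fixed balls.

A *block* consists of an interval $I=(\tau_1,\tau_2]$, possibly empty, a set of pending sparks, and two expressions $E^-\subset E^+$, its *ends*, such that
$$\mu(E^-(\mathbf 0))=\tau_1,\qquad\mu(E^+(\mathbf 1))=\tau_2.$$
We denote the block by $I$ as well, and put
$$A_I=E^+(\mathbf 1)\setminus E^-(\mathbf 0),\qquad R_I=\bigcup_\omega\big(E^+(\omega)\setminus E^-(\omega)\big)\subset A_I,\qquad r(I)=\frac{|I|}{10^6\varepsilon}.$$
Thus $\mu(A_I)=|I|$. The set $R_I$ is Borel, since settings with finitely many pending sparks on suffice in the union.

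For nonempty $I$, let $s(I)$ be the power of $2$ with $s(I)\le|I|<2s(I)$. A spark is *tight* in $I$ if $u_b<2s(I)$, and *loose* otherwise. Let $G$ be the set of loose pending sparks.

There are two kinds of blocks.

- In a *free block* the ends contain no fixed balls. Both ends are called *moving*.
- In a *sweep block* with centre $z$ we have $E^\pm=\Phi^-\cup(\Phi^+\cap V^\pm)$, where $\Phi^-\subset\Phi^+$ contain no fixed balls and $V^-\subset V^+$. Each $V^\pm$ is either a ball $B(z,p^\pm)$ with $p^\pm\in F_z$ (a *fixed* end), or is built from $\emptyset$, $Y$ and fires with centre $z$ (a *moving* end).

A fire *created in* $I$ has period $\overline I$. Its tight sparks due in $I$ become pending. Its other sparks are frozen, on if they are due by $\tau_2$ and off otherwise. For its sparks we put $W_b=R_I\cap3b$, and we keep these sets in all later blocks.

The construction maintains three properties.

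- **(B1)** Tight pending sparks are due in $I$. For $\tau\in[\tau_1,\tau_2]$, we get a legal pair by switching on exactly those tight pending sparks that are due by $\tau$ and setting the loose ones arbitrarily.
- **(B2)** Membership of $x$ in $E^\pm(\omega)$ depends on a pending spark $b$ only if $x\in W_b$.
- **(B3)** If both ends are fixed, then $p^+-p^-\ge4r(I)$.

To *split* a block along expressions $E^-=E_0\subset\dots\subset E_n=E^+$, *giving $G$ to child $j$*, proceed as follows. Let $\omega_i(\tau)$ set the tight sparks as in (B1), with $G$ off if $i<j$ and on if $i\ge j$. The function $\tau\mapsto\mu(E_i(\omega_i(\tau)))$ is a nondecreasing self-map of $[\tau_1,\tau_2]$, so it has a least fixed point. Call this point $\sigma_i$ for $0<i<n$, and put $\sigma_0=\tau_1$ and $\sigma_n=\tau_2$. Then $\sigma_0\le\dots\le\sigma_n$.

Child $i$ has interval $(\sigma_{i-1},\sigma_i]$ and ends $E_{i-1},E_i$. Its pending sparks are the tight pending sparks of the parent that are due in this interval, together with $G$ if $i=j$. The others are frozen as in $\omega_i(\sigma_i)$. We forget the sparks of fires that no longer occur in the description of the child.

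The sets $A$ of the children partition $A_I$. Property (B1) is preserved: when a spark first becomes loose, it is due in the current interval, whose length is less than $u_b$. Both of its values are therefore legal throughout that interval.

### The construction

For a power $s$ of $2$, let $\Lambda_s(\tau)$ be the sum of the loads $L_{R_J,2Ks}(\tau)$ of all fires created in blocks $J\ni\tau$ with $|J|\ge s$.

A block $I$ is *short* if $|I|\le\delta$. A block that is not short is *bad* if, for some $s\ge s(I)$, the contribution of its strict ancestors to $\Lambda_s$ has average greater than $1/200$ over $I$. Short and bad blocks are *terminal*.

A tight pending spark is active on a part of $I$ of length at least $u_b/2$. Consequently,
$$\sum_{b\text{ tight, pending}}\mu(W_b)\le|I|/100\qquad\text{in every nonterminal block.}\tag{3.1}$$

We start with the free block $(0,\mu(X)]$ with ends $\emptyset$ and $Y$. To each nonterminal block we apply the first of the following five steps that is applicable. Write $r=r(I)$, $g=\sum_{b\in G}\mu(W_b)$, and
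$$E[T]=E^-\cup(E^+\cap T).$$
In a sweep block, $E[T]$ is the end corresponding to $V^-\cup(V^+\cap T)$.

**Step 1 (release).** *Suppose that $G\neq\emptyset$ and an end is moving.* If $E^-$ is moving, split along $E^-\subset E^-\subset E^+$ and give $G$ to the first child. Otherwise split along $E^-\subset E^+\subset E^+$ and give $G$ to the second. In this *released* child, freeze $G$ off in the lower end and on in the upper end. It is a free block. The other child has the same kind as its parent.

**Step 2 (covering).** *Suppose that the block is free*, so that $G=\emptyset$. List the balls of $\bigcup_m\mathcal B_m$ of radius at least $r$ as $b_1,\dots,b_n$, in order of increasing radius. The last one has radius $1$ and contains $X$. For $i<n$, create a fire $T_i$ with centre $z_{b_i}$ and range $[r_{b_i},2r_{b_i}]$. Then $b_i\subset T_i\subset3b_i$. Split along the expressions $E[T_1\cup\dots\cup T_i]$.

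Child $i$ starts a *sweep of $b_i$*. It is a sweep block with centre $\gamma(b_i)$, with its two ends as $\Phi^\pm$, and with $V^-=\emptyset$, $V^+=Y$. All children of a sweep block that are not declared free belong to the same sweep.

**Step 3 (pause).** *Suppose that both ends are fixed and $g>|I|/100$.* Create a fire $T$ with centre $z$ and range $[p^-+r,p^-+2r]$. By Lemma 2.3(a) and (B3), $V^-\subset T\subset V^+$. Split at the moving end $E[T]$, giving $G$ to the first child.

In the remaining cases we have a sweep block with $g\le|I|/100$. Let $A^*$ be $A_I$ with all sets $W_b$ of pending sparks removed. Then $\mu(A^*)\ge0.98|I|$. By (B2), $A^*\subset E^+(\mathbf 0)\setminus E^-(\mathbf 1)$, and hence $A^*\subset V^+(\mathbf 0)\setminus V^-(\mathbf 1)$.

**Step 4 (halving).** *Suppose that for some $p\in F_z$ both $A^*\cap B(z,p)$ and $A^*\setminus B(z,p)$ have measure at least $|I|/10$.* Take the least such $p$. The dichotomy in Lemma 2.3(a) is preserved by unions and intersections. Applied to $V^-(\tau_2,\mathbf 1)$ and $V^+(\tau_1,\mathbf 0)$, it gives $V^-\subset B(z,p)\subset V^+$. Split at the fixed end given by $B(z,p)$. Both children have length at least $|I|/10$, and (2.2) gives (B3).

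The recipient of $G$ is random. If $l_i$ is the length that child $i$ would have on receiving $G$, choose it with probability $l_i/(l_1+l_2)$. Monotonicity of the least fixed point gives $l_1+l_2\ge|I|$.

**Step 5 (excision).** *Otherwise*, each $p\in F_z$ leaves less than $|I|/10$ of $A^*$ on one side. Since $\nu_z(F_z)=0$, some component $(p,q)$ of $U_z$ satisfies
$$\mu\big(A^*\cap\{p<d(z,\cdot)<q\}\big)\ge0.78|I|.$$
By (2.2), $q-p\ge10r$. Create fires $T\subset T'$ with centre $z$ and ranges $[p+r,p+2r]$ and $[q-3r,q-2r]$. Split along $E^-\subset E[T]\subset E[T']\subset E^+$, giving $G$ to the middle child.

A fixed lower end has $p^-\le p$, and a fixed upper end has $p^+\ge q$. Hence the two new ends can be written without fixed balls, and we declare the middle child free. On its set $R$ we have $\rho_z\ge r$. Its set $A$ contains $A^*\cap\{p+3r<d(z,\cdot)\le q-3r\}$, so the other two children have length at most $|I|/4$.

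Property (B2) is preserved in all steps, because $E[T]$ agrees with $E^-$ outside $R_I$. We also have
$$R_{\rm child}\subset\bigcup_{b\in G}W_b\ \text{ for a released child},\qquad R_{\rm child}\subset R_I\ \text{ for every other child}.\tag{3.2}$$

Suppose that a sweep of $b\in\mathcal B_m$ was started by covering $J$, and that $x$ lies in the set $R$ of one of its blocks. Then
$$x\in3b,\qquad r(J)\le r_b,\qquad\min(\rho_{\gamma(b)}(x),r_b)\le w_{m+1}(x)<404\,r(J).\tag{3.3}$$
The lower bound for $w_{m+1}(x)$ comes from (2.5). If the upper bound failed, $x$ would lie in a ball of $\mathcal B_{m+1}$ listed before $b$, and so could not belong to $R$.

**Lemma 3.2.** *Each branch contains at most $C$ blocks with a given value of $s(\cdot)$. In particular, the construction is finite and has depth at most $CN$.*

*Proof.* While $s(\cdot)$ is unchanged, no new loose pending sparks appear. So Steps 1 and 3 occur at most once each. Step 4 multiplies the length by at most $0.9$. After Step 5, only the free child can keep the same value of $s(\cdot)$.

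It remains to see that Step 2, applied to $J$, is followed by Step 4 in any nonterminal child $I$ with $s(I)=s(J)$. By (3.3), either $r_b<404r(J)$, or $\rho_{\gamma(b)}<404r(J)$ on $R_I$. By (2.1) and (2.2), the part of $A^*\subset R_I$ lying over any component of $U_{\gamma(b)}$ has measure at most
$$2\cdot404\cdot400\,\varepsilon r(J)<0.33|J|<0.78|I|.$$
This excludes Step 5. ∎

### The load has exponential tails

Fix a power $s\ge\delta/2$ of $2$, and let $t=2Ks$. For a fire $e$ created in $J$, with centre $z_e$, range of length $\ell_e$ and set $Q_e$, define its *weight* by
$$v_e(x)=\frac{r(J)}{\ell_e}\mathbf 1_{R_J\cap Q_e}(x).$$
If $|J|\ge s$, put
$$a(J)=\frac1{|J|}\sum_{e\text{ created in }J}\int v_e(x)\,y_t(z_e,x)\,d\mu(x).$$
Otherwise put $a(J)=0$.

The *history* of a block $I$ consists of the choices made in its strict ancestors, together with $\mathcal G(r(I))$. The ancestors use only guides determined by $\mathcal G(r(I))$. So, given the history, the remaining variables $\xi$ are still independent exponentials.

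**Lemma 3.3.** *Given the history of $I$, the expected value of $\sum|J|a(J)$, taken over $I$ and its descendants, is at most $C|I|$.*

*Proof.* We may assume that $I$ is nonterminal. Fix $x\in A_I$ and put $r_0=r(I)$. Let $k(x)$ be the number of tight pending sparks of $I$ with $x\in W_b$. Call a fire *new* if it is created in $I$ or a descendant. By (3.1), it suffices to prove
$$\mathbb E\sum_e v_e(x)y_t(z_e,x)\le C(1+k(x)),\tag{3.4}$$
where $e$ runs over the new fires created in blocks of length at least $s$. Only the branch of blocks $J$ with $x\in A_J$ contributes. Each block contributes total weight at most $C$, so the total weight never exceeds $CN$.

Until the last paragraph of the proof, condition also on all the guides. The *owner* of a fire from Step 2 is the ball for which it was created. The owner of a fire from Step 3 or 5 is the ball of the current sweep. If $v_e(x)>0$ and the owner is $b\in\mathcal B_m$, then $x\in3b$. In Steps 3 and 5 we also have $\rho_{\gamma(b)}\le4r\le4r_b$ on $Q_e$. Thus $y_t(z_e,x)$ is one of the terms of $\Sigma_m(t)$, and the same holds with any $t'$ in place of $t$.

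Let $n_b$ be the expected total weight at $x$ of the new fires owned by $b$, and let $n=\max_bn_b<\infty$. By Lemma 3.2, Step 2 contributes at most $C\min(1,r_0/r_b)$ to $n_b$. By (3.3), the other steps contribute only if $w_{m+1}(x)<404r_0$, or if $I$ itself belongs to a sweep of $b$. Hence the generations with $w_m(x)>r_0$ have total expected weight at most $C(1+n)$. For every $t'>0$ it follows that
$$\mathbb E\sum_{m:\ w_m(x)\ge t'}\ \sum_{e\text{ new, owned in }\mathcal B_m}v_e(x)y_{t'}(z_e,x)\le C(1+n)(1+S(t')).\tag{3.5}$$
We now bound $n_b$ for a fixed $b\in\mathcal B_m$.

*Excisions.* In Step 5 we have $0.9r\le\rho_{\gamma(b)}\le4r$ on $Q_e$. By Lemma 3.2, this step contributes at most $C$ to $n_b$.

*Pauses in one sweep.* Consider the nonterminal blocks $J$ of one sweep that have two fixed ends and satisfy $x\in R_J$. Each of them comes from Step 4. Let $g'(J)$ be the contribution to $g(J)$ of the sparks that were tight in the parent of $J$. Such a spark is due in $J$ and satisfies $|J|<u_b<20|J|$, so it is active throughout $J$.

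Since both ends are fixed, the spark belongs to a fire occurring in $\Phi^\pm$. It was therefore tight in the block $J_0$ whose covering started the sweep, and it is counted in $\Lambda_{s(J_0)}$. Different blocks $J$ give different sparks. The last of our blocks is not bad, and so
$$\sum_Jg'(J)/|J|\le20/200.\tag{3.6}$$

Put $\eta=g(J)/|J|$ on our blocks, and $\eta=0$ on the other blocks of the branch. In Step 4, only one child $i$ can have $x\in R$, and it is determined by $d(z,x)$ before the recipient of $G$ is chosen. The expected inherited part of $\eta$ is therefore at most
$$\frac{l_i}{l_1+l_2}\cdot\frac{g(J)}{l_i}\le\frac{g(J)}{|J|}.$$
(If an end is moving in Step 4, then $g(J)=0$.) Every other step resets $\eta$ to $0$, and a pause does so from a value above $1/100$. By (3.6), the expected number of pauses after the first is at most $10$.

*The number of sweeps.* Let $J$ and $J'$ be consecutive blocks of the branch, not above $I$, whose coverings start sweeps of $b$ with $x\in R$.

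Suppose first that there is no released child between them. By (3.2), $x$ stays in $R$ throughout, and the first sweep is left through the middle child of an excision. Thus $\rho_{\gamma(b)}(x)\ge r(J')$, and (3.3) gives $r(J')\le w_{m+1}(x)<404r(J')$. This happens at most $C$ times.

Otherwise, apply (3.2) to the last released child between them. It shows that a spark $b'$ with $x\in W_{b'}$ was released. This spark was tight in $J$, or in a later block where its fire was created. Hence
$$r_{b'}\le2K|J|\le r(J)\le t':=\min(r_b,r_0).$$
Each spark is released at most once along the branch. If its fire is not new, it is counted by $k(x)$. If its fire is new, the owner has radius at least $r(J')>w_{m+1}(x)/404$, so it belongs to a generation of index at most $m+1$.

By Lemma 2.4(b), a new fire $e$ has in expectation at most $C\varepsilon v_e(x)y_{t'}(z_e,x)$ such sparks. Generations up to $m$ are covered by (3.5), and generation $m+1$ has expected weight at most $Dn$. The expected number of sweeps is thus at most
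$$C+k(x)+C\varepsilon(1+n)(1+S(t')).$$

Let $S^*$ be the maximum of $S(t')$ over the powers $t'$ of $2$ in $[\delta,1]$. Since $S(r_0)\le2D$, the three estimates give
$$n\le C(1+k(x))+C\varepsilon(1+n)(1+S^*).$$
For a small constant $c_2$, the inequality $S^*\le c_2/\varepsilon$ therefore implies $n\le C(1+k(x))$.

Finally, average over the guides. By Lemma 2.2,
$$\mathbb P(S^*>c_2/\varepsilon)\le CNe^{-c/\varepsilon}\le1/N$$
if $c_0$ is small. On this event use the bound $CN$. Off this event use (3.5) with $t'=t$, which applies because $|J|\ge s$ implies $r(J)\ge t$. Since $\mathbb ES(t)\le C$, we obtain (3.4). ∎

**Lemma 3.4.** $\displaystyle\mathbb E\int_0^{\mu(X)}e^{c\Lambda_s(\tau)/\varepsilon}\,d\tau\le2\mu(X)$.

*Proof.* Let $I_0\supset I_1\supset\cdots$ be the blocks containing $\tau$, and put $\Gamma(\tau)=\sum_ja(I_j)$. Fix $\tau$ and $\lambda\le c/\varepsilon$. Applying Lemma 2.4(a) successively to the fires created in these blocks gives
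$$\mathbb E\exp\big(\lambda\Lambda_s(\tau)-C\lambda\varepsilon\Gamma(\tau)\big)\le1.$$

Now choose $\tau$ uniformly and independently of the construction. Given $I_j$ and its history, $\tau$ is uniform in $I_j$. So Lemma 3.3 bounds the conditional expectation of $\sum_{i\ge j}a(I_i)$ by $C$. Lemma 2.1 gives $\mathbb Ee^{c\Gamma(\tau)}\le2$. Take $\lambda$ to be a small multiple of $1/\varepsilon$ and apply the Cauchy–Schwarz inequality. ∎

*Proof of Proposition 3.1.* For each nonempty short block $I$, obtain $X_I$ from $A_I$ by removing the sets $W_b$ of the tight pending sparks and, for each fixed end, the annulus $\{|d(z,\cdot)-p^\pm|\le|I|\}$.

Let $s_0$ be the power of $2$ with $s_0\le\delta<2s_0$. By (2.2) and the argument for (3.1), the measure removed is at most $C\varepsilon|I|+2\int_I\Lambda_{s_0}$. A bad block satisfies
$$|I|\le400\int_I\Lambda_s\mathbf 1_{\{\Lambda_s>1/400\}}$$
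for one of at most $CN$ values of $s$. By Lemma 3.4, the expected total loss is at most
$$C\big(\varepsilon+Ne^{-c/\varepsilon}\big)\mu(X)\le C\varepsilon\mu(X),$$
again for small $c_0$. Fix an outcome with at most this loss.

It remains to prove the separation. For each terminal block put $S_I^-=E^-(\tau_1,\mathbf 0)$ and $S_I^+=E^+(\tau_2,\mathbf 1)$. In the natural order of the terminal blocks, the upper set of each is the lower set of the next. Moreover,
$$(S_I^-)^{+|I|}\subset S_I^+.\tag{3.7}$$
This follows from Lemma 2.3(b) if an end is moving. If both ends are fixed, apply that lemma to $\Phi^\pm$ and use (B3).

Let $x\in X_I$, and let $\omega$ have the tight pending sparks on and the loose ones off. It is legal at $\tau_2$, and (B2) gives $x\notin E^-(\omega)$. By Lemma 2.3(b),(c), $x\notin(S_I^-)^{+|I|}$. Here, if the lower end is fixed, we apply the lemma to $\Phi^\pm$ and use that $x$ is outside the removed annulus. Symmetrically, the opposite setting is legal at $\tau_1$ and shows that $B(x,|I|)\subset S_I^+$.

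Let $x'\in X_J$, where $J$ follows $I$. Applying (3.7) to the blocks in between, and using that $Y$ is a normed space, we get
$$B(x,\operatorname{diam}(I\cup J))\subset(S_J^-)^{+|J|}.$$
The set on the right does not contain $x'$. ∎

## 4. Doubling spaces at the threshold can be mapped onto a segment

We need one published result.

**Theorem 4.1** (Howroyd [3]). *Let $\varphi$ be a continuous gauge with $\varphi(2r)\le C\varphi(r)$. Every analytic subset of a complete separable metric space with positive $\mathcal H^\varphi$ measure has a compact subset of positive and finite $\mathcal H^\varphi$ measure.*

*Proof of Theorem 1.1.* Apply Theorem 4.1 and the usual upper density bound for sets of finite Hausdorff measure. We obtain a compact set $X\subset A$ of diameter at most $1$ and a nonzero measure $\mu$ on $X$ such that
$$\mu(B(x,r))\le\eta\varphi_0(r)\qquad(x\in X,\ 0<r\le1).$$
Multiplying $\mu$ by a constant, we can make $\eta$ as small as we wish.

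It suffices to find a Lipschitz function $f$ on $A$ with $|f(X)|>0$. Indeed, composing $f$ with
$$y\mapsto\frac{|f(X)\cap(-\infty,y]|}{|f(X)|}$$
then gives a Lipschitz map onto $[0,1]$. So we may assume that every distance function $d(z,\cdot)$, $z\in X$, maps $X$ to a null set.

Take a small $\varepsilon_0$, put $\varepsilon_i=2^{-i}\varepsilon_0$ and $\delta_i=\exp(-e^{c_0/\varepsilon_i})$, and let $\eta\le\min(\varepsilon_0,c_0/4)$. Then $\mu$ satisfies (2.1) with $\varepsilon_0$.

The restriction of $\mu$ to any set of measure at most $\delta_i$ satisfies (2.1) with $\varepsilon_{i+1}$. This is trivial for $r\ge\delta_i/\varepsilon_{i+1}$. For smaller $r$ we have $r\le\sqrt{\delta_i}$, so $\log\log(100/r)\ge c_0/(2\varepsilon_i)$ and $\eta\varphi_0(r)\le\varepsilon_{i+1}r$.

Apply Proposition 3.1 to $\mu$ with $\varepsilon_0$. Then apply it to each $\mu|_{X_I}$ with $\varepsilon_1$, taking the new sets inside $X_I$ and translating the new intervals into $\overline I$. Continue in this way. The set $X_\infty$ of points that survive every stage has measure at least
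$$\mu(X)\prod_i(1-C\varepsilon_i)>0.$$

For $x\in X_\infty$, let $f(x)$ be the common point of the closures of its intervals. If $x$ and $x'$ are first separated into intervals $I$ and $J$, then
$$|f(x)-f(x')|\le\operatorname{diam}(I\cup J)\le d(x,x').$$
If they are never separated, then $f(x)=f(x')$. So $f$ is $1$-Lipschitz. For every interval $H$ and every $i$ we have $\mu(f^{-1}(H))\le|H|+2\delta_i$. Hence $f(X_\infty)$ is not a null set, and any Lipschitz extension of $f$ to $A$ has the required property. ∎

A change of metric sharpens the Hölder conclusion of [12] for doubling spaces and $k=1$.

**Corollary 4.2.** *Let $A$ be an analytic subset of a complete doubling metric space with $\mathcal H^1(A)>0$. Then $A$ can be mapped onto $[0,1]$ by a function with modulus of continuity $O(r\log\log\frac1r)$.*

*Proof.* The function $\phi(r)=r\log\log(100/r)$ is increasing and concave on $(0,1]$. Extend it by a constant for $r>1$. Then $\phi\circ d$ is a metric. It is doubling on a compact subset of $A$ of positive length and diameter at most $1$, because $\phi(r/4)\le\phi(r)/2$ for $r\le1$. Also $\varphi_0(\phi(r))\ge r$ for small $r$. Apply Theorem 1.1 to this subset in the new metric, and extend the resulting function. ∎

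## 5. Planar sets beyond the threshold that cannot be mapped onto a segment

We first construct a finite building block. A loss of a factor $n$ in the image requires only about $2^n$ scales.

**Lemma 5.1.** *Let $n\ge1$ and $M=100n$. There are $\lambda\ge(2M^2)^{-2^n}$ and a finite union $E\subset[0,1]\times[0,2/M]$ of horizontal segments of total length $1$ with the following properties.*

1. *The lengths of the segments are integer multiples of $\lambda$, and their mutual distances are at least $\lambda/(2M)$.*
2. *$\mathcal H^1(E\cap S)\le5\operatorname{diam}S$ for every set $S$.*
3. *$|f(E)|\le8/n$ for every $1$-Lipschitz $f:\mathbb R^2\to\mathbb R$.*

*Proof.* Put $h=1/M$, $E_0=[0,1]\times\{0\}$ and $\lambda_0=1$. If $E_j$ has $N_j$ segments, let $M'=M^2N_j$ and $\lambda_{j+1}=\lambda_j/(2M')$. Define $E_{j+1}=L\cup L'$, where
$$L=\bigcup_{0\le i<M}\Big(\frac{E_j}{2M}+\Big(\frac iM,0\Big)\Big),\qquad L'=\bigcup_{0\le i<M'}\Big(\frac{E_j}{2M'}+\Big(\frac i{M'},h\Big)\Big).$$
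We take $E=E_n$ and $\lambda=\lambda_n$. Since $N_{j+1}\le2M^2N_j^2$, we have $2M^2N_j\le(2M^2)^{2^j}$. This gives the bound for $\lambda$, and property 1 follows by induction.

For property 2, let $\Delta=\operatorname{diam}S$. A layer whose copies are spaced $\varrho$ apart contributes at most $\Delta/2+\varrho$. If $S$ meets both layers, then $\Delta\ge h/2$. If it meets two copies in one layer, then $\Delta\ge\varrho/2$. In both cases the bound follows. Otherwise $S$ meets at most one copy, and we use induction.

For property 3, let $a_j$ be the supremum of $|f(E_j)|$ over all $1$-Lipschitz $f$. Clearly $a_{j+1}\le a_j\le1$. Fix $f$, and put $\beta=|f(L)|\le a_j/2$ and $g(t)=f(t,h)$ for $t\in[0,1]$. The set $f(L)$ consists of at most $MN_j$ intervals and lies within $h$ of the interval $g([0,1])$. Therefore
$$H=\{y\in g([0,1]):\ [y-2/M',\,y+2/M']\subset f(L)\}$$
has measure at least $\beta-6h$. Since $g$ is $1$-Lipschitz, so does $g^{-1}(H)$.

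If $[i/M',(i+1)/M']$ meets $g^{-1}(H)$, then $f$ maps the corresponding copy in $L'$ into $f(L)$. Hence
$$|f(E_{j+1})|\le\beta+(1-\beta+6h)\frac{a_j}2\le a_j-\frac{a_j^2}4+3ha_j.$$
If $a_n>8/n$, then $a_j\ge24h$ for all $j\le n$. This gives $1/a_{j+1}\ge1/a_j+1/8$ for $j<n$, a contradiction. ∎

**Theorem 5.2.** *Let $\varphi$ satisfy the monotonicity assumptions of Theorem 1.2, and suppose that*
$$\limsup_{r\to0}\frac{\varphi(r)}r\log\log\frac1r=\infty.$$
*Then there is a compact set $A\subset\mathbb R^2$ with $\mathcal H^\varphi(A)>0$ all of whose Lipschitz images in $\mathbb R$ are null.*

*Proof.* Write $\psi(r)=\varphi(r)/r$. We construct nested families of closed squares with disjoint interiors. At each stage the squares have a common side $\sigma$ and carry a common mass $m\le\varphi(\sigma)$. We start with one small square of side $\sigma_0$ and mass $m_0=\varphi(\sigma_0)$.

Given a stage, choose a very small $r$ for which $\psi(r)\log\log\frac1r$ is very large. Put
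$$n=\lfloor\log\log\tfrac1r\rfloor,\qquad q=\Big\lceil\frac m{\sigma\psi(r)}\Big\rceil,\qquad\ell=\frac\sigma q.$$
Divide each square into $q^2$ subsquares of side $\ell$, and place in each of them a copy of the set of Lemma 5.1, scaled by $\ell$.

We have $q=O(n)$ and $\log(1/\lambda)=o(\log\frac1r)$, so we may assume $r\le\ell\lambda/(10M)$. Choose $\sigma'\in[r,2r]$ such that $\ell\lambda/\sigma'$ is an integer. Cut the segments into pieces of length $\sigma'$ and erect a square above each piece. These squares lie in the subsquares and have disjoint interiors. Distribute the mass equally among them. Each receives
$$m'=\frac{m\sigma'}{q\sigma}\le\psi(r)\sigma'\le\varphi(\sigma').$$

A $1$-Lipschitz function on the plane maps the new squares in one subsquare onto a set of measure at most $8\ell/n+2\sigma'/\lambda\le9\ell/n$. Thus the image of the whole new stage has measure at most
$$\frac{m_0}m\,q^2\,\frac{9\ell}n\le\frac{9m_0}n\Big(\frac1{\psi(r)}+\frac\sigma m\Big).$$
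By the choice of $r$, this can be made arbitrarily small. Let these bounds tend to $0$, and let $A$ be the intersection of the stages. Real-valued Lipschitz functions extend to the plane, so all Lipschitz images of $A$ in $\mathbb R$ are null.

The masses define a measure $\mu$ on $A$. Let $S$ have diameter $\Delta\in[\sigma',\sigma)$. If $\Delta\ge\ell$, then $S$ meets $O(\Delta^2/\ell^2)$ subsquares, so
$$\mu(S)\le C\varphi(\sigma)\Delta^2/\sigma^2\le C\varphi(\Delta).$$
If $\Delta<\ell$, then $S$ meets $O(1)$ subsquares, and property 2 of Lemma 5.1 gives $\mu(S)\le C\psi(r)\Delta\le C\varphi(\Delta)$. By the mass distribution principle, $\mathcal H^\varphi(A)>0$. ∎

*Proof of Theorem 1.2.* Theorem 1.1 gives $3\Rightarrow1$. The implication $1\Rightarrow2$ is trivial, and Theorem 5.2 gives $2\Rightarrow3$. ∎

## 6. Questions for further research

Our results concern one-dimensional targets and doubling spaces. Each restriction leads to a question.

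1. What is the optimal gauge for Lipschitz maps onto $[0,1]^k$ when $k\ge2$? For Borel subsets of $\mathbb R^n$, the projection theorem and [2] show that $\int_0\varphi(r)r^{-k-1}\,dr<\infty$ is sufficient. Our construction relies on the order of the real line and does not address this case.

2. How does the threshold change when the doubling assumption is weakened? A natural class to consider is that of the non-exploding spaces of [12], in which the doubling constant at scale $r$ may grow like $r^{-o(1)}$.

## References

[1] Y. Bartal, Probabilistic approximation of metric spaces and its algorithmic applications, *Proc. 37th FOCS* (1996), 184–193.

[2] A. Gáspár, Solution of Laczkovich's Lipschitz mapping problem, arXiv:2610.38834.

[3] J. D. Howroyd, On dimension and on the existence of sets of finite positive Hausdorff measure, *Proc. London Math. Soc.* (3) 70 (1995), 581–604.

[4] T. Keleti, A peculiar set in the plane constructed by Vituškin, Ivanov and Melnikov, *Real Anal. Exchange* 20 (1994/95), 291–312.

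[5] T. Keleti, A. Máthé and O. Zindulka, Hausdorff dimension of metric spaces and Lipschitz maps onto cubes, *Int. Math. Res. Not.* (2014), 289–302.

[6] R. Z. Khas'minskii, On positive solutions of the equation $\mathfrak Au+Vu=0$, *Theory Probab. Appl.* 4 (1959), 309–318.

[7] J. Kleinberg and É. Tardos, Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields, *J. ACM* 49 (2002), 616–639.

[8] A. Kolmogoroff, Beiträge zur Maßtheorie, *Math. Ann.* 107 (1933), 351–366.

[9] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

[10] M. Mendel and A. Naor, Ultrametric subsets with large Hausdorff dimension, *Invent. Math.* 192 (2013), 1–54.

[11] A. G. Vitushkin, L. D. Ivanov and M. S. Melnikov, Incommensurability of the minimal linear measure with the length of a set, *Dokl. Akad. Nauk SSSR* 151 (1963), 1256–1259.

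[12] O. Zindulka, Mapping Borel sets onto balls and self-similar sets by Lipschitz and nearly Lipschitz maps, arXiv:1802.08095.
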